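\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbN}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\EP}{\mathsf{EP}}
\newcommand{\SL}{\mathrm{SL}_3(\mathbb Z)}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cstar}{$\mathrm{C^*}$}

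\title{An Extension Principle for the Calkin algebras of $\ell_p$ and $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Under the Open Colouring Axiom, every homomorphism from the Calkin algebra of $\ell_p$ or $c_0$ to that of a separable space with the bounded approximation property is spatial. The existence of an outer automorphism of the Calkin algebra of $\ell_p$ is independent of $\ZFC$ for $1<p<\infty$, and refutable in $\ZFC$ for $p=1$.
\end{abstract}
\maketitle

\section{Introduction}
The objects studied here are Calkin algebras of complex Banach spaces, the quotients $\cQ(X)=\cB(X)/\mathcal K(X)$ of the bounded operators by the compact ones, together with their homomorphisms\footnote{Homomorphisms are linear, multiplicative and bounded, and need not be unital. For $X=\ell_p$ or $c_0$, boundedness is automatic by \cite{Joh}.}.

One obtains such homomorphisms by amplifying and conjugating. If $V\colon X^r\to Y$ and $U\colon Y\to X^r$ are bounded and $UV-1$ is compact, then $T\mapsto VT^{(r)}U$, where $T^{(r)}=T\oplus\dots\oplus T$, passes to a homomorphism $\cQ(X)\to\cQ(Y)$. By a theorem of Eidelheit (\cite{Eid}), every isomorphism $\cB(X)\to\cB(Y)$ is a conjugation. Does this rigidity survive in the quotient? For automorphisms of $\cQ(\ell_2)$ this was asked by Brown, Douglas and Fillmore (\cite{BDF}). We consider the same question for the other classical sequence spaces, in a form modelled on Farah's weak Extension Principle for \v Cech--Stone remainders (\cite[\S4]{FaAQ}).

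\begin{definition}
A homomorphism $\cQ(X)\to\cQ(Y)$ is \emph{spatial} if it is induced by $T\mapsto VT^{(r)}U$ for some $r\geq0$ and some $V$ and $U$ as above.

We write $\EP(X)$ for the statement that every homomorphism $\cQ(X)\to\cQ(Y)$ is spatial, whenever $Y$ is a separable Banach space with the bounded approximation property.
\end{definition}

Some set theoretic hypothesis is needed. Phillips and Weaver constructed outer automorphisms of $\cQ(\ell_2)$ from the Continuum Hypothesis $\CH$ (\cite{PW}), and these refute $\EP(\ell_2)$. In Proposition~\ref{prop:CH} we check that the later construction of \cite[\S1]{Fa11} and \cite{CF} also works for $c_0$ and for $\ell_p$, $1<p<\infty$.

In the other direction, Farah proved that Todor\v cevi\'c's Open Colouring Axiom $\OCA$ makes all automorphisms of $\cQ(\ell_2)$ inner (\cite{Fa11}), and Vaccaro showed from the same axiom that its $^*$-endomorphisms are spatial (\cite{Vac}). With Martin's Axiom added, lifting theorems were obtained for coronas of separable \cstar-algebras (\cite{MV,Vig}). Vignati and Yilmaz used them to prove the weak Extension Principle (\cite{VY}) and its noncommutative version (\cite{VY2}); see \cite{AFT} for recent progress on the stability problems involved. All of this work concerns \cstar-algebras. For $c_0$, or for $\ell_p$ with $p\neq2$, we know of no earlier proof that all automorphisms of the Calkin algebra can be inner.

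Our main result covers all of these spaces.

\begin{theorem}\label{thm:main}
Assume $\OCA$. Then $\EP(c_0)$ holds, and so does $\EP(\ell_p)$ for $1\leq p<\infty$.
\end{theorem}

Thus, under $\OCA$, these Calkin algebras have only inner automorphisms, and each determines its underlying space among the separable spaces with the bounded approximation property. For $p=1$ these two conclusions require no additional axiom.

\begin{theorem}\label{thm:l1}
In $\ZFC$, if $Y$ is separable and has the bounded approximation property, then every isomorphism $\cQ(\ell_1)\to\cQ(Y)$ is spatial. In particular, all automorphisms of $\cQ(\ell_1)$ are inner.
\end{theorem}

The plan is taken from \cite{VY}: lift the map on two overlapping families of blocks, one even and one odd, replace the approximate liftings by exact homomorphisms, and glue. The lifting theorem and the Ulam stability result used there do not apply to $\cQ(Y)$, so we need substitutes. We get a local lifting by adapting arguments of Veli\v ckovi\'c (\cite{Vel}) and Farah (\cite{Fa11}). Averaging over a compact group then makes the images of the coordinate projections exact. For matrix blocks we use stability only in fixed dimension: a block is moved far out, corrected there, and moved back, which is a variant of the use of isometries in \cite{Fa11}. For Theorem~\ref{thm:l1}, a spectral gap on the compact operators of $\ell_1$ shows that the isomorphism is definable on the blocks. The way $\SL$ is used there is inspired by Ozawa's proof that $\cB(\ell_1)$ is not amenable (\cite{Oza}); property (T) was applied to $\cQ(\ell_2)$ in \cite{Fa23}.

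Our general references are \cite{LT} for Banach spaces, \cite{Kec} for descriptive set theory, and \cite{Tod} for $\OCA$, which is consistent relative to $\ZFC$.

\section{Proof of the main results}

Throughout, $X$ is $c_0$ or $\ell_p$ with $1\leq p<\infty$, $Y$ is separable with the bounded approximation property, and $\Phi\colon\cQ(X)\to\cQ(Y)$ is a homomorphism. We write $S\equiv T$ when $S-T$ is compact, and $\Phi(T)$ for the image of the class of $T$. We first record that the target space can be changed.

\begin{prp}\label{prop:target}
Let $\Phi_0\colon\cQ(X)\to\cQ(Y_0)$ be spatial. Suppose that $A\colon Y_0\to Y$ and $B\colon Y\to Y_0$ satisfy $\Phi=A\Phi_0(\cdot)B$ and $BA\Phi_0(1)=\Phi_0(1)$, modulo compact operators. Then $\Phi$ is spatial.
\end{prp}
\begin{proof}
Let $V$ and $U$ implement $\Phi_0$. Then $V\equiv VUV$ and $BAVU\equiv VU$, so $(UB)(AV)\equiv1$. The operators $AV$ and $UB$ implement $\Phi$.
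\end{proof}

A separable space with the bounded approximation property is isomorphic to a complemented subspace of a space with a basis (\cite[Theorem 1.e.13]{LT}). By Proposition~\ref{prop:target} and a renorming, we may assume that $Y$ has a bimonotone basis. We fix the following notation.
\begin{itemize}
\item $e_i$ are the unit vectors of $X$ and $e_{ij}=e_i\otimes e_j^*$ are the matrix units. For $S\subseteq\bbN$, $P_S$ is the coordinate projection and $X_S$ is its range.
\item $R_m$ are the basis projections of $Y$, and $R_m^\perp=1-R_m$.
\item $\Phi_*\colon\cB(X)\to\cB(Y)$ is any function lifting $\Phi$ with $\norm{\Phi_*(T)}\leq M\norm T$, where $M=\norm\Phi+1$.
\item $(I_n)$ is a partition of $\bbN$ into finite intervals with $|I_n|\to\infty$. The set $D_n$ is a finite $2^{-n}$-dense subset of the unit ball of $\cB(X_{I_n})$ which contains $P_S$ for all $S\subseteq I_n$.
\item $\sD=\prod_nD_n$, and $x\in\sD$ is identified with $\sum_nx_n\in\cB(X)$. For $b\subseteq\bbN$, $\sD_b$ consists of the $x$ vanishing outside $b$, and $\one_b=\sum_{n\in b}P_{I_n}$.
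\end{itemize}
Closed balls of $\cB(Y)$ are given the strong operator topology. They are Polish, multiplication is continuous on them, and the norm is lower semicontinuous. This makes $\cB(Y)$ a standard Borel space. Three elementary facts will be used repeatedly.
\begin{enumerate}
\item\label{f:block} Let $(J_k)$ be pairwise disjoint finite sets and let $T_k\in\cB(X_{J_k})$ be uniformly bounded. The \emph{block diagonal} operator $\sum T_k$ has norm $\sup\norm{T_k}$, and it is compact if and only if $\norm{T_k}\to0$.
\item\label{f:int} The essential norm of $Z\in\cB(Y)$ is $\norm Z_e=\lim_m\norm{R_m^\perp Z}$. Hence $\mathcal K(Y)$ is Borel. By dominated convergence, the strong integral of a strongly continuous family of compact operators over a compact metrizable group is compact.
\item\label{f:cube} Every nonmeager subset of $\sD_b$ with the Baire property contains a \emph{cube}, that is, a set $t+\sD_{b'}$ with $b'\subseteq b$ infinite and $t\in\sD_{b\setminus b'}$. To see this, start in a basic open set in which the set is comeager. Alternately leave one coordinate free, and fix finitely many further ones so as to enter the next dense open set for all values of the coordinates left free so far.
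\end{enumerate}

Recall that $\OCA$ says that if $\cX$ is a separable metrizable space and $K\subseteq[\cX]^2$ is open, then either $[H]^2\subseteq K$ for some uncountable $H\subseteq\cX$, or $\cX$ is a countable union of sets containing no pair from $K$. It implies that any $\aleph_1$ functions in $\bbN^\bbN$ are eventually dominated by a single one (\cite{Tod}). By \cite{Moo} it also implies $\OCA_\infty$, of which we need the following consequence. If $K_0\supseteq K_1\supseteq\cdots$ are open subsets of $[\cX]^2$, then one of the following holds:
\begin{itemize}
\item $\cX=\bigcup_m\cX_m$ with $[\cX_m]^2\cap K_m=\emptyset$;
\item there is an uncountable $H$ with $[H]^2\subseteq K_0$ such that every uncountable subset of $H$ contains a pair from $K_m$, for every $m$.
\end{itemize}

Say that $\Phi$ is \emph{analytic on $b$} if $\{(x,Z)\in\sD_b\times\cB(Y)\mid Z\text{ lifts }\Phi(x)\}$ is analytic.

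\begin{prp}\label{prop:local}
Assume $\OCA$. Then $\Phi$ is analytic on some infinite set.
\end{prp}
\begin{proof}
Identify the index set of the blocks with the tree $2^{<\bbN}$. Let $\cX$ consist of all $(b,x)$ where $b$ is an infinite subset of a branch and $x\in\sD_b$. Topologise $\cX$ by identifying $(b,x)$ with $(b,x,\Phi_*(\one_b),\Phi_*(x))$. Let $\e$ range over the positive rationals. Put $\{(b,x),(b',x')\}$ in $K_m^\e$ if $b$ and $b'$ lie on different branches, $x$ and $x'$ agree on $b\cap b'$, and, for at least one ordering of the pair,
\begin{equation}\label{eq:colour}
\norm{R_m^\perp(\Phi_*(x)\Phi_*(\one_{b'})-\Phi_*(\one_b)\Phi_*(x'))}>\e.
\end{equation}
These sets are open and decrease with $m$.

\begin{claim}
For every $\e$ we can write $\cX=\bigcup_m\cX_m^\e$ with $[\cX^\e_m]^2\cap K_m^\e=\emptyset$.
\end{claim}
\begin{proof}
Otherwise let $H$ be as in the second alternative above. There is $w\in\sD$ with $w\one_b=\one_bw=x$ for all $(b,x)\in H$. The operators
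\[
C_1(b,x)=\Phi_*(x)-\Phi_*(\one_b)\Phi_*(w),\qquad C_2(b,x)=\Phi_*(x)-\Phi_*(w)\Phi_*(\one_b)
\]
are compact and have norm at most $2M^2$. Let $\eta=\e/(4M^2)$. Passing to an uncountable subset of $H$, we find $l\leq m$ such that $\norm{R_l^\perp C_i(b,x)}\leq\eta$ and $\norm{R_m^\perp\Phi_*(\one_b)R_l}\leq\eta$ for all $(b,x)\in H$ and $i=1,2$. For a pair from $H$, the left side of \eqref{eq:colour} is
\[
\norm{R_m^\perp(C_1(b,x)\Phi_*(\one_{b'})-\Phi_*(\one_b)C_2(b',x'))}\leq M\eta+2M^2\eta+M\eta\leq\e,
\]
a contradiction.
\end{proof}

Choose a countable dense subset of each $\cX_m^\e$, and fix a branch $a$ different from the countably many branches used by their elements.

\begin{claim}\label{claim:cover}
Let $b\subseteq a$ be infinite and fix $\e$. There are a comeager $C\subseteq\sD_b$ and Borel sets $\cG_m\subseteq\sD_b\times\cB(Y)$ such that, for $x\in C$, all sections $(\cG_m)_x$ have norm diameter at most $3\e$, and one of them contains a lift of $\Phi(x)$.
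\end{claim}
\begin{proof}
Let $H_m=\{x\mid(b,x)\in\cX_m^\e\}$ and $F_m(x)=R_m^\perp\Phi_*(x)\Phi_*(\one_b)$. The sets $H_m$ cover $\sD_b$, and $F_m(x)$ lifts $\Phi(x)$. Let $O_{m,l}$ be the union of the open sets $O\subseteq\sD_b$ for which $\{F_m(x)R_l\mid x\in H_m\cap O\}$ has diameter at most $3\e$.

We check that $O_{m,l}$ is dense. Let $O$ be a basic open set, determined by a finite $s\subseteq b$. We may assume that there is $x\in H_m\cap O$. By the choice of $a$ there is $(b',x')\in\cX_m^\e$, on another branch, such that $s\subseteq b'$, $x'$ agrees with $x$ on $s$, and $\norm{(\Phi_*(\one_{b'})-\Phi_*(\one_b))R_l}\leq\e/(2M)$. The points of $\sD_b$ agreeing with $x'$ on the finite set $b\cap b'$ form a nonempty open $O'\subseteq O$. If $y,z\in H_m\cap O'$, comparing both with $(b',x')$ gives
\[
\norm{R_m^\perp(\Phi_*(y)-\Phi_*(z))\Phi_*(\one_{b'})}\leq2\e.
\]
Hence $\norm{(F_m(y)-F_m(z))R_l}\leq3\e$, and $O'\subseteq O_{m,l}$.

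Now take $C=\bigcap_{m,l}O_{m,l}$, and let $\cG_m$ be the closure of the graph of $F_m\restriction H_m$.
\end{proof}

\begin{claim}\label{claim:one}
Let $b\subseteq a$ be infinite and fix $\e$. There are an infinite $b'\subseteq b$ and an analytic $\Gamma\subseteq\sD_{b'}\times\cB(Y)$ such that, for all $x\in\sD_{b'}$, the section $\Gamma_x$ contains every lift of $\Phi(x)$, and $\norm{Z-\Phi_*(x)}_e\leq3M\e$ for all $Z\in\Gamma_x$.
\end{claim}
\begin{proof}
Suppose not. Starting inside the set $C$ of Claim~\ref{claim:cover}, we construct decreasing cubes $t_m+\sD_{b_m}$. Given the $m$-th cube, split $b_m$ into infinite sets $b'$ and $b''$. Let $\Gamma$ be the set of $(x,Z')\in\sD_{b'}\times\cB(Y)$ such that, for comeager many $y\in\sD_{b''}$,
\begin{equation}\label{eq:right}
\text{there is }Z\in(\cG_m)_{t_m+x+y}\text{ with }Z\Phi_*(\one_{b'})\equiv Z'.
\end{equation}
The quantifier ``for comeager many'' preserves analytic sets (\cite[Theorem 29.22]{Kec}), so $\Gamma$ is analytic. Its sections are closed under compact perturbations and have $\norm\cdot_e$-diameter at most $3M\e$. By our assumption, there is therefore $x\in\sD_{b'}$ with $\Phi_*(x)\notin\Gamma_x$. For this $x$ and $Z'=\Phi_*(x)$, the set of $y$ for which \eqref{eq:right} fails is coanalytic and nonmeager, so it contains a cube $t+\sD_{b_{m+1}}$. Let $t_{m+1}=t_m+x+t$.

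By compactness some $w$ lies in all the cubes. For some $m$, the section $(\cG_m)_w$ contains a lift $Z$ of $\Phi(w)$. With $b'$ and $x$ as at stage $m$, the operator $Z\Phi_*(\one_{b'})$ lifts $\Phi(w\one_{b'})=\Phi(x)$. This contradicts the choice of the next cube.
\end{proof}

Claim~\ref{claim:one} gives infinite sets $b_1\supseteq b_2\supseteq\cdots$ and analytic sets $\Gamma_l$ which work on $b_l$ for $\e=1/l$. Let $b$ be infinite and almost contained in every $b_l$. For $x\in\sD_b$, an operator $Z$ lifts $\Phi(x)$ exactly when $(x\one_{b_l},Z)\in\Gamma_l$ for all $l$. So $\Phi$ is analytic on $b$.
\end{proof}

The next three statements are proved in $\ZFC$. Call $\Phi$ \emph{normalised} if the following two conditions hold.
\begin{itemize}
\item $Y$ has a $1$-unconditional decomposition into finite-dimensional, possibly zero, subspaces $Y_i$, whose coordinate projections $Q_S$ lift $\Phi(P_S)$ for all $S\subseteq\bbN$.
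\item $\Phi$ has a strongly continuous lifting on $\sD$, for some choice of $(I_n)$ and $(D_n)$.
\end{itemize}
In this case we write $Y_S=Q_SY$ and $Q_i=Q_{\{i\}}$. Fact \eqref{f:int} holds with $R_m=Q_{[0,m)}$, and no basis of $Y$ is needed.

\begin{prp}\label{prop:normal}
If $\Phi$ is analytic on an infinite set, then there is a normalised $\Phi_0$ such that $\Phi$ is spatial whenever $\Phi_0$ is.
\end{prp}
\begin{proof}
By the Jankov--von Neumann theorem (\cite[Theorem 18.1]{Kec}), $\Phi$ has a bounded Baire measurable lifting $F$ on the given set. It is continuous on a comeager set, hence on a cube $t+\sD_b$. Replacing it by $x\mapsto F(t+x)-F(t)$, we get a continuous lifting $F$ on $\sD_b$.

Let $\Lambda=\bigcup_{n\in b}I_n$, and let $G_N$ be the compact group $\{1-2P_S\mid S\subseteq\Lambda\setminus[0,N)\}$. The continuous map $F_0(1-2P_S)=1-2F(P_S)$ lifts a homomorphism from $G_0$ to the invertible group of $\cQ(Y)$.

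\begin{claim}
For some $N$ there is a strongly continuous representation $\rho$ of $G_N$ on $Y$ with $\rho(g)\equiv F_0(g)$ for all $g\in G_N$.
\end{claim}
\begin{proof}
Let $F_1(g)=\int F_0(gk)F_0(k)\,dk$, and write $d_i(g,h)=F_i(g)F_i(h)-F_i(gh)$. Then $F_1$ is continuous, and $F_1(g)\equiv F_0(g)$ by fact \eqref{f:int}. Moreover,
\[
d_1(g,h)=\iint\big(F_0(gk)d_0(k,hl)+d_0(gk,khl)\big)F_0(l)\,dk\,dl.
\]
Both $(k,hl)$ and $(gk,khl)$ are uniformly distributed on $G_0^2$. The mean of $\norm{R_n^\perp d_0}$ over $G_0^2$ tends to $0$ as $n\to\infty$, and for fixed $n$ we have $\sup_g\norm{R_m^\perp F_0(g)R_n}\to0$ as $m\to\infty$. It follows that $\sup_{g,h}\norm{R_m^\perp d_1(g,h)}\to0$.

Let $A(g)=F_1(g)-F_1(1)$ and $F_2(g)=1+R_m^\perp A(g)$. Then $F_2(g)\equiv F_0(g)$, $F_2(1)=1$, and $F_2$ has a bound $L$ independent of $m$. Also
\[
d_2(g,h)=R_m^\perp\big(d_1(g,h)-d_1(g,1)-d_1(1,h)+d_1(1,1)\big)-R_m^\perp A(g)R_mA(h).
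\]
Since $\norm{A(g)R_m}\to0$ as $g\to1$, by choosing first $m$ and then $N$ we can make $\norm{d_2}\leq\delta$ on $G_N^2$, for any prescribed $0<\delta\leq1/2$.

We finish with the usual iteration (\cite{HK,Kaz}). For $h\in G_N$ we have $\norm{F_2(h)^2-1}\leq\delta$, so $\norm{F_2(h)^{-1}}\leq2L$. Put $u(g,h)=F_2(gh)F_2(h)^{-1}$ and $F_3(g)=\int_{G_N}u(g,h)\,dh$. Then $F_3$ is continuous, $F_3(1)=1$, $F_3(g)\equiv F_2(g)$, and both $u(g,h)$ and $F_3(g)$ are within $2L\delta$ of $F_2(g)$. From $u(gk,h)=u(g,kh)u(k,h)$ we get
\[
F_3(gk)-F_3(g)F_3(k)=\int(u(g,kh)-F_3(g))(u(k,h)-F_3(k))\,dh,
\]
so $\norm{d_3}\leq16L^2\delta^2$. If $\delta$ is small enough in terms of $L$, repeating this step gives a sequence which converges uniformly in norm to the required $\rho$.
\end{proof}

The idempotent $Q_S=\frac12(1-\rho(1-2P_S))$ lifts $\Phi(P_S)$. The characters of $G_N$ correspond to finite sets $\chi\subseteq\Lambda\setminus[0,N)$, and their eigenspaces $Y^\chi$ span a dense subspace of $Y$. On $Y^\chi$, the operator $Q_S$ is $1$ if $|\chi\cap S|$ is odd, and $0$ otherwise.

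There is $N'\geq N$ such that every $\chi$ with $Y^\chi\neq0$ has at most one element $\geq N'$. If not, choose such sets $\chi_k$, each having distinct elements $s_k$ and $s_k'$ above all the earlier sets. Recursively select $S\subseteq\{s_k\mid k\in\bbN\}$ and $S'\subseteq\{s'_k\mid k\in\bbN\}$ so that all $|\chi_k\cap S|$ and $|\chi_k\cap S'|$ are odd. Then $Q_SQ_{S'}$ is the identity on an infinite-dimensional subspace, although it lifts $\Phi(P_SP_{S'})=0$.

Remove finitely many elements from $b$ so that $\min\Lambda\geq N'$. For $S\subseteq\Lambda$ we now have $Q_S=\sum_{i\in S}Q_{\{i\}}$ strongly. The $Q_{\{i\}}$ are mutually orthogonal compact idempotents, so they give an unconditional finite-dimensional decomposition of $Y_0=Q_\Lambda Y$. Renorm $Y_0$ to make it $1$-unconditional.

Let $W$ be the isometry of $X$ onto $X_\Lambda$ given by the increasing enumeration of $\Lambda$, and let $W'=W^{-1}P_\Lambda$. Then $T\mapsto Q_\Lambda\Phi_*(WTW')\restriction Y_0$ induces a normalised homomorphism $\Phi_0$. Proposition~\ref{prop:target} applies with $A=\Phi_*(W')\restriction Y_0$ and $B=Q_\Lambda\Phi_*(W)$.
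\end{proof}

For sequences of operators we write $A_k\approx B_k$ if $\norm{A_k-B_k}\to0$. In the normalised setting, $Q_{J_k}K\approx0$ whenever $K$ is compact and the $J_k$ are pairwise disjoint. The following is a version of a theorem of Johnson and Parrott (\cite{JP}).

\begin{lemma}\label{lem:diag}
Let $\Phi$ be normalised. Let $(J_k)$ and $(J_k')$ each be a sequence of pairwise disjoint finite sets, and suppose that $T=\sum_kP_{J_k'}TP_{J_k}$. Then $\sum_kQ_{J_k'}\Phi_*(T)Q_{J_k}$ converges strongly to a lift of $\Phi(T)$.
\end{lemma}
\begin{proof}
For $s\in\{\pm1\}^\bbN$, the operator $(\sum s_kQ_{J_k'})\Phi_*(T)(\sum s_kQ_{J_k})$ lifts $\Phi(T)$. Integrate over $s$ and use fact \eqref{f:int}.
\end{proof}

\begin{prp}\label{prop:blocks}
Let $\Phi$ be normalised and let $(J_k)$ be pairwise disjoint nonempty finite sets. For all large $k$ there are uniformly bounded homomorphisms $\beta_k\colon\cB(X_{J_k})\to\cB(Y_{J_k})$ with $\beta_k(e_{ii})=Q_i$ such that
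\[
Q_{J_k}\Phi_*(T)Q_{J_k}\approx\beta_k(T_k)
\]
for every block diagonal $T=\sum T_k$.
\end{prp}
\begin{proof}
We first treat some of the blocks $I_n$. Let $F$ be a continuous lifting on $\sD$ and put $F_n(x)=Q_{I_n}F(x)Q_{I_n}$. Each $F_n$ is norm continuous. If $x$ and $x'$ agree on an infinite set, then $F_n(x)\approx F_n(x')$ along that set.

Let $l_0=0$. Given $l_k$, the closed sets
\[
\{y\in\sD_{[l_k,\infty)}\mid\norm{F_n(s+y)-F_n(y)}\leq2^{-k}\text{ for all }n\geq m,\ s\in\sD_{[0,l_k)}\},\qquad m\in\bbN,
\]
cover $\sD_{[l_k,\infty)}$. By the Baire category theorem, the $m$-th set contains $t_k+\sD_{[\nu_k,\infty)}$ for some $m$, some $\nu_k>\max(m,l_k)$ and some $t_k\in\sD_{[l_k,\nu_k)}$. Choose $l_{k+1}>\nu_k$ so that changing coordinates $\geq l_{k+1}$ changes $F_{\nu_k}$ by at most $2^{-k}$. Put $b=\{\nu_k\mid k\in\bbN\}$ and $\alpha_{\nu_k}(d)=F_{\nu_k}(t_k+d)$ for $d\in D_{\nu_k}$. For $x\in\sD_b$ we get
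\[
F_{\nu_k}(x)\approx F_{\nu_k}\Big(x+\sum_jt_j\Big)\approx\alpha_{\nu_k}(x_{\nu_k}).
\]
Extend $\alpha_n$ to the unit ball of $\cB(X_{I_n})$ by passing to a nearest point of $D_n$. Along $b$ we have $Q_{I_n}\Phi_*(T)Q_{I_n}\approx\alpha_n(T_n)$ for every contraction $T=\sum_{n\in b}T_n$. The $T_n$ can be chosen independently, so Lemma~\ref{lem:diag} shows that the defects of $\alpha_n$ in linearity and multiplicativity tend to $0$ uniformly on the unit balls. Likewise $\max_{i\in I_n}\norm{\alpha_n(e_{ii})-Q_i}\to0$.

Let $i_0=\min I_n$. For large $n\in b$ and all $i\in I_n$, the maps $v_i=Q_i\alpha_n(e_{ii_0})\restriction Y_{i_0}$ are thus isomorphisms onto $Y_i$, with approximate inverses $Q_{i_0}\alpha_n(e_{i_0i})\restriction Y_i$. The formula $\gamma_n(e_{ij})=v_iv_j^{-1}Q_j$ defines a homomorphism $\cB(X_{I_n})\to\cB(Y_{I_n})$, and $\max_{i,j}\norm{\gamma_n(e_{ij})-\alpha_n(e_{ij})}\to0$. For each fixed $\kappa$, therefore, $\gamma_n-\alpha_n\to0$ uniformly on contractions supported on the first $\kappa$ points of $I_n$. Diagonalising, we find $I_n'\subseteq I_n$ with $|I_n'|\to\infty$ such that $\gamma_n-\alpha_n\to0$ uniformly on the unit ball of $\cB(X_{I_n'})$.

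Now consider $(J_k)$. Choose an increasing sequence $(n_k)$ in $b$ and an injection $g$ on $J=\bigcup J_k$ with $g[J_k]\subseteq I'_{n_k}$. Let $W=\sum_{i\in J}e_{g(i)i}$ and $W'=\sum_{i\in J}e_{ig(i)}$. By Lemma~\ref{lem:diag}, $\Phi(W)$ and $\Phi(W')$ are lifted by
\[
w=\sum_{i\in J}Q_{g(i)}\Phi_*(W)Q_i\quad\text{and}\quad w'=\sum_{i\in J}Q_i\Phi_*(W')Q_{g(i)}.
\]
We have $w'w\equiv Q_J$ and $ww'\equiv Q_{g[J]}$. So the restrictions $w_k\colon Y_{J_k}\to Y_{g[J_k]}$ of $w$ are invertible for large $k$, and $w_k^{-1}\approx w'\restriction Y_{g[J_k]}$. Define $\beta_k(T_k)=w_k^{-1}\gamma_{n_k}(WT_kW')w_k$. Since $\Phi_*(T)\equiv w'\Phi_*(WTW')w$ for block diagonal $T$, these maps are as required.
\end{proof}

Let $\mathcal F$ be the set of nondecreasing $f\in\bbN^\bbN$ with $f(i)\geq i$ for all $i$, ordered by eventual domination. For $f\in\mathcal F$ let $\Delta_f=\{(i,j)\mid i\leq j\leq f(i)\}$.

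\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:local} and \ref{prop:normal}, we may assume that $\Phi$ is normalised. A \emph{symbol} for $\Phi$ is a family of linear maps $\sigma(i,j)\colon Y_i\to Y_j$, for $i\leq j$, such that
\begin{equation}\label{eq:symbol}
Q_{j_k}\Phi_*\Big(\sum_le_{j_li_l}\Big)Q_{i_k}\approx\sigma(i_k,j_k)
\end{equation}
whenever $i_k\leq j_k$ and the sets $\{i_k,j_k\}$ are pairwise disjoint. Restricting the sum to a subsequence changes the left side, along that subsequence, by a null sequence, because $\Phi_*(TP_S)\equiv\Phi_*(T)Q_S$. To verify \eqref{eq:symbol} it is therefore enough to do so on some subsequence of each such sequence of pairs.

\begin{claim}\label{claim:symbol}
$\Phi$ has a symbol.
\end{claim}
\begin{proof}
Given $f\in\mathcal F$, partition $\bbN$ into consecutive finite intervals $J_k$ with $f[J_k]\subseteq J_k\cup J_{k+1}$. Apply Proposition~\ref{prop:blocks} to the even blocks $J_{2k}\cup J_{2k+1}$ and to the odd blocks $J_{2k+1}\cup J_{2k+2}$. For $(i,j)\in\Delta_f$ with $i\in J_k$, let $\sigma^f(i,j)$ be the image of $e_{ji}$ under the homomorphism attached to $J_k\cup J_{k+1}$. Where this is undefined, let $\sigma^f(i,j)=0$. Then $\sigma^f$ satisfies \eqref{eq:symbol} for pairs from $\Delta_f$. In particular $\sigma^f-\sigma^g$ tends to $0$ on $\Delta_f\cap\Delta_g$.

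Identify $f$ with $(f,\sigma^f)$, in the product topology, and fix $l\geq1$. Let $K$ be the open set of pairs $\{f,g\}$ such that $\norm{\sigma^f-\sigma^g}>1/l$ somewhere on $\Delta_f\cap\Delta_g$. Suppose that $[H]^2\subseteq K$ and $|H|=\aleph_1$, and let $h\in\mathcal F$ eventually dominate all members of $H$. There is $n$ such that, for uncountably many $f\in H$, we have $\norm{\sigma^f(i,j)-\sigma^h(i,j)}\leq1/(2l)$ whenever $(i,j)\in\Delta_f$ and $i\geq n$. Two of these functions agree below $n$ and have $\sigma$-values within $1/l$ of each other on the finitely many remaining points. This contradicts $[H]^2\subseteq K$.

By $\OCA$, $\mathcal F$ is a countable union of sets containing no pair from $K$. One of them, say $H_l$, is cofinal in $\mathcal F$. Let $\sigma_l(i,j)=\sigma^f(i,j)$ for some $f\in H_l$ with $(i,j)\in\Delta_f$, or $0$ if there is none. Then $\limsup\norm{\sigma_l-\sigma^f}\leq1/l$ on $\Delta_f$, for every $f\in\mathcal F$. As $f$ is arbitrary,
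\[
\limsup_i\ \sup_{j\geq i}\norm{\sigma_l(i,j)-\sigma_{l'}(i,j)}\leq1/l+1/l'.
\]
Choose an increasing sequence $(n_l)$ such that this supremum is at most $3/l'$ for $i\geq n_l$ and $l'\leq l$. Let $\sigma(i,j)=\sigma_l(i,j)$ for $n_l\leq i<n_{l+1}$, and $0$ for $i<n_1$. Then $\sigma-\sigma^f$ tends to $0$ on every $\Delta_f$, so $\sigma$ is a symbol.
\end{proof}

The rest of the proof does not use $\OCA$. For any $(J_k)$ and $(\beta_k)$ as in Proposition~\ref{prop:blocks}, applying \eqref{eq:symbol} to a worst pair in each block gives
\begin{equation}\label{eq:match}
\max_{i\leq j\text{ in }J_k}\norm{\beta_k(e_{ji})-\sigma(i,j)}\to0.
\end{equation}
It follows that there are $n_0$ and $L$ such that $\sigma(i,j)$ is invertible, with $\norm{\sigma(i,j)^{\pm1}}\leq L$, whenever $n_0\leq i\leq j$. It also follows that
\[
\lim_i\ \sup_{l\geq j\geq i}\norm{\sigma(j,l)\sigma(i,j)-\sigma(i,l)}=0.
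\]
Indeed, a failure of either statement would be witnessed by pairwise disjoint sets of size at most $3$, contrary to \eqref{eq:match}.

Let $E=Y_{n_0}$ and $r=\dim E$. If $r=0$ then $Y$ is finite-dimensional and $\Phi=0$, so assume $r\geq1$. Fix a nonprincipal ultrafilter $\mathcal U$, and for $i\geq n_0$ let
\[
u_i=\lim_{l\to\mathcal U}\sigma(i,l)^{-1}\sigma(n_0,l)\colon E\to Y_i.
\]
Then $\norm{u_i^{\pm1}}\leq L^2$ and
\begin{equation}\label{eq:cob}
\lim_i\ \sup_{j\geq i}\norm{\sigma(i,j)u_i-u_j}=0.
\end{equation}
View $X^r$ as $X\otimes E$, normed as the $\ell_p$-sum or $c_0$-sum of copies of $E$. On finitely supported vectors beyond $n_0$, define $V(e_i\otimes\xi)=u_i\xi$.

\begin{claim}\label{claim:V}
After a change on finitely many coordinates, $V$ extends to a Fredholm operator $X\otimes E\to Y$. If $U$ is an inverse of $V$ modulo compact operators, then $U\Phi_*(T)V\equiv T\otimes1$ for every block diagonal $T$.
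\end{claim}
\begin{proof}
Take any $(J_k)$ and $(\beta_k)$, and let $i_k=\min J_k$. For large $k$ define
\[
V_k\colon X_{J_k}\otimes E\to Y_{J_k},\qquad V_k(x\otimes\xi)=\beta_k(x\otimes e_{i_k}^*)u_{i_k}\xi.
\]
These maps are onto, and $\beta_k(T_k)V_k=V_k(T_k\otimes1)$. They are uniformly bounded, as $r$ is fixed. They are also uniformly bounded below, since $\beta_k(e_{i_k}\otimes x^*)V_k=u_{i_k}(x^*\otimes1)$ for every functional $x^*$ on $X_{J_k}$. By \eqref{eq:match} and \eqref{eq:cob}, $V_k=V(1+\eta_k)$, where
\[
\eta_k=\bigoplus_{i\in J_k}\big(u_i^{-1}\beta_k(e_{ii_k})u_{i_k}-1\big)\approx0.
\]
So $V$ is bounded above and below on $X_{J_k}\otimes E$, uniformly for large $k$. Since $(J_k)$ was arbitrary, there is $n_1$ such that $V$ is bounded above and below on all finitely supported vectors beyond $n_1$. It therefore extends to an isomorphism of $X_{[n_1,\infty)}\otimes E$ onto $Y_{[n_1,\infty)}$. Let $V$ vanish on the other coordinates, and let $U=V^{-1}Q_{[n_1,\infty)}$.

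If $T=\sum T_k$ is block diagonal, Lemma~\ref{lem:diag} gives $U\Phi_*(T)V\equiv\sum_kUQ_{J_k}\Phi_*(T)Q_{J_k}V$. The blocks satisfy
\[
UQ_{J_k}\Phi_*(T)Q_{J_k}V\approx(1+\eta_k)(T_k\otimes1)(1+\eta_k)^{-1}\approx T_k\otimes1.
\]
We conclude by fact \eqref{f:block}, which holds equally in $X\otimes E$.
\end{proof}

\begin{claim}\label{claim:all}
$U\Phi_*(T)V\equiv T\otimes1$ for every $T\in\cB(X)$.
\end{claim}
\begin{proof}
Suppose that $Z=U\Phi_*(T)V-T\otimes1$ is not compact. There are $\xi\in E$ and a bounded sequence $(z_k)$ in $X$ such that the vectors $Z(z_k\otimes\xi)$ are uniformly separated. We may assume that $z_k$, $Tz_k$ and $Z(z_k\otimes\xi)$ converge coordinatewise. A gliding hump argument applied to $z_{2k}-z_{2k+1}$ gives disjoint finite intervals $J_k$ and a bounded sequence $x_k\in X_{J_k}$ such that
\begin{itemize}
\item $\norm{(1-P_{J_k})Tx_k}\leq2^{-k}$, and
\item $Z(x_k\otimes\xi)$ tends to $0$ coordinatewise, with norms bounded away from $0$.
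\end{itemize}
Choose uniformly bounded functionals $x_k^*$ supported on $J_k$ with $x_k^*(x_k)=1$, and let $\Pi=\sum x_k\otimes x_k^*$. Both $\Pi$ and $T\Pi$ are block diagonal modulo compact operators, so Claim~\ref{claim:V} shows that $Z(\Pi\otimes1)$ is compact. But it sends $x_k\otimes\xi$ to $Z(x_k\otimes\xi)$, and the latter sequence has no convergent subsequence.
\end{proof}
By Claims~\ref{claim:V} and \ref{claim:all}, $\Phi_*(T)\equiv V(T\otimes1)U$ for all $T$. Hence $\Phi$ is spatial.
\end{proof}

We turn to $\ell_1$, where the following spectral gap takes the place of the first colouring.

\begin{lemma}\label{lem:gap}
There are a countably infinite set $\Omega$, a finite $\mathcal A\subseteq\cB(\ell_1(\Omega))$ and a constant $C$ such that every compact $B\colon\ell_1(\Omega)\to\ell_1(\Omega\times\bbN)$ satisfies
\[
\norm B\leq C\max_{A\in\mathcal A}\norm{BA-(A\otimes1)B}.
\]
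\end{lemma}
\begin{proof}
Let $\Sigma$ be a finite symmetric generating set of $\SL$. By property (T), the Schreier graphs of the finite transitive actions of this group have expansion bounded away from $0$ (\cite[\S6.1]{BHV}). Applying this to level sets, we get $\kappa$ such that
\begin{equation}\label{eq:poincare}
\sum_{o\in O}|\varphi(o)-\bar\varphi|\leq\kappa\sum_{\gamma\in\Sigma}\sum_{o\in O}|\varphi(\gamma o)-\varphi(o)|
\end{equation}
for every finite transitive $\SL$-set $O$ and every $\varphi\colon O\to\mathbb C$ with mean $\bar\varphi$.

For an odd prime $q$ let $O_q=\mathbb F_q^3\setminus\{0\}$, and let $\Omega=\bigsqcup_qO_q$. If $q\neq q'$, then $\SL$ maps onto $\mathrm{SL}_3(\mathbb F_q)\times\mathrm{SL}_3(\mathbb F_{q'})$, so it acts transitively on $O_q\times O_{q'}$. Choose $s\colon\Omega\to\{\pm1\}$ with mean $0$ on each $O_q$. Choose $g\colon\Omega\to\Omega$ such that every $\omega\in\Omega$ is the constant value of $g$ on infinitely many $O_q$. Let $\mathcal A$ consist of the operators
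\[
e_o\mapsto e_{\gamma o}\ \ (\gamma\in\Sigma),\qquad e_o\mapsto s(o)e_o,\qquad e_o\mapsto e_{g(o)}.
\]

Let $\delta$ be the maximum in the statement, and fix $\omega\in\Omega$ and $\eta>0$. Since $B$ is compact, there is a finite union $\Omega'$ of sets $O_{q'}$ such that every $Be_o$ has mass at most $\eta$ outside $\Omega'\times\bbN$. Pick $O_q$ disjoint from $\Omega'$ on which $g$ equals $\omega$. Let $\varphi(o,o',j)=(Be_o)(o',j)$ on $O_q\times\Omega'\times\bbN$, and let $\bar\varphi$ be obtained by averaging $\varphi$ over each set $O_q\times O_{q'}\times\{j\}$. Write $|\cdot|_1$ for the $\ell_1$-norm divided by $|O_q|$.

By \eqref{eq:poincare}, $|\varphi-\bar\varphi|_1\leq\kappa|\Sigma|\delta$. The operator associated with $s$ gives $|(s(o)-s(o'))\varphi|_1\leq\delta$. Since $s$ has mean $0$,
\[
|\bar\varphi|_1=|(s(o)-s(o'))\bar\varphi|_1\leq(1+2\kappa|\Sigma|)\delta.
\]
Hence $\norm{Be_o}\leq(1+3\kappa|\Sigma|)\delta+\eta$ for some $o\in O_q$. The operator associated with $g$ gives $\norm{Be_\omega}\leq\norm{Be_o}+\delta$. As $\norm B=\sup_\omega\norm{Be_\omega}$, we can take $C=2+3\kappa|\Sigma|$.
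\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
Let $X=\ell_1$ and let $\Phi$ be an isomorphism. We used $\OCA$ only in Proposition~\ref{prop:local} and Claim~\ref{claim:symbol}, so it suffices to prove their conclusions in $\ZFC$.

We first show that $\Phi$ is analytic on $\bbN$. This property persists when $Y$ is then embedded as a complemented subspace of a space with a basis. Fix a bijection between $\bbN$ and $\Omega\times\bbN$. Through it, regard the operators $A\otimes1$ and $1\otimes T$ as elements of $\cB(X)$. Do the same for the inclusion $\iota\colon y\mapsto e_\omega\otimes y$, for a fixed $\omega$, and for its coordinate left inverse $\iota'$. Thus $\iota'(1\otimes T)\iota=T$. We assert that, for $x\in\sD$ with matrix $(x_{ij})$, an operator $Z'$ lifts $\Phi(x)$ if and only if there is $Z\in\cB(Y)$ such that
\begin{itemize}
\item $[Z,\Phi_*(A\otimes1)]\equiv0$ for all $A\in\mathcal A$,
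\item $Z\Phi_*(1\otimes e_{jj})\equiv\sum_ix_{ij}\Phi_*(1\otimes e_{ij})$ for all $j$, and
\item $Z'\equiv\Phi_*(\iota')Z\Phi_*(\iota)$.
\end{itemize}
The sums are finite and the three conditions are Borel, so this gives analyticity.

If $Z'$ lifts $\Phi(x)$, take $Z=\Phi_*(1\otimes x)$. Conversely, let $Z$ be as above. As $\Phi$ is onto, $Z$ lifts $\Phi(1\otimes x+S)$ for some $S$. As $\Phi$ is injective, all $[S,A\otimes1]$ and $S(1\otimes e_{jj})$ are compact. Given $\delta>0$, choose $m$ such that $P=1\otimes P_{[m,\infty)}$ satisfies $\norm{P[S,A\otimes1]}\leq\delta$ for all $A\in\mathcal A$. Lemma~\ref{lem:gap} applies to each compact operator $y\mapsto PS(y\otimes e_j)$ and bounds its norm by $C\delta$. Therefore $\norm{PS}\leq C\delta$, and $\norm{P_{[m,\infty)}\iota'S\iota}\leq C\delta$. So $\iota'S\iota$ is compact, and $Z'$ lifts $\Phi(x)$.

Next we show that every normalised homomorphism on $\cQ(\ell_1)$, again denoted $\Phi$, has a symbol. Fix an injection $(i,j)\mapsto n(i,j)>j$ on pairs $i\leq j$. The operators
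\[
S_0=\sum_{i\leq j}e_{i\,n(i,j)}\quad\text{and}\quad S_1=\sum_{i\leq j}e_{j\,n(i,j)}
\]
are contractions on $\ell_1$. Let $\tau_0(i,j)$ and $\tau_1(i,j)$ be the restrictions of $Q_i\Phi_*(S_0)$ and $Q_j\Phi_*(S_1)$ to $Y_{n(i,j)}$. Put $\sigma(i,j)=\tau_1(i,j)\tau_0(i,j)^{-1}$ when $\tau_0(i,j)$ is an isomorphism onto $Y_i$, and $0$ otherwise.

Given pairwise disjoint pairs $i_k\leq j_k$, let $n_k=n(i_k,j_k)$. Pass to a subsequence on which the sets $J_k=\{i_k,j_k,n_k\}$ are pairwise disjoint, and apply Proposition~\ref{prop:blocks}. With $N=\{n_k\mid k\in\bbN\}$ we have $S_0P_N=\sum e_{i_kn_k}$ and $S_1P_N=\sum e_{j_kn_k}$. Hence $\tau_0(i_k,j_k)\approx\beta_k(e_{i_kn_k})$ and $\tau_1(i_k,j_k)\approx\beta_k(e_{j_kn_k})$. It follows that $\sigma(i_k,j_k)\approx\beta_k(e_{j_ki_k})$, which is \eqref{eq:symbol}.

Thus $\Phi$ is spatial. The statement on automorphisms is contained in Corollary~\ref{cor:iso} below.
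\end{proof}

\begin{corollary}\label{cor:iso}
Let $Y$ be separable with the bounded approximation property.
\begin{enumerate}
\item Under $\OCA$, there is a nonzero homomorphism $\cQ(X)\to\cQ(Y)$ if and only if $Y$ has a complemented subspace isomorphic to $X$.
\item Under $\OCA$, and in $\ZFC$ if $X=\ell_1$, every isomorphism $\cQ(X)\to\cQ(Y)$ is conjugation by a Fredholm operator. Hence $\cQ(X)\cong\cQ(Y)$ if and only if $X\cong Y$, and all automorphisms of $\cQ(X)$ are inner.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $r$, $V$ and $U$ implement a nonzero homomorphism. Then $r\geq1$ and $UV$ is Fredholm, so a finite-codimensional subspace of $X^r$ embeds complementably in $Y$. Such a subspace is isomorphic to $X$. The converse in (1) is clear.

For an isomorphism we also have $VU\equiv1$. So $V$ is Fredholm, and $T\mapsto T^{(r)}$ maps $\cQ(X)$ onto $\cQ(X^r)$, which forces $r=1$. Since $X$ is isomorphic to its hyperplanes, $Y\cong X$.
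\end{proof}

It remains to see that $\ell_1$ is the only one of our spaces for which the axiom can be dropped. The argument is that of \cite[\S1]{Fa11} and \cite{CF}.

\begin{prp}\label{prop:CH}
Assume $\CH$, and let $X$ be $c_0$ or $\ell_p$ with $1<p<\infty$. Then $\cQ(X)$ has $2^{\aleph_1}$ automorphisms, and so it has outer ones.
\end{prp}
\begin{proof}
For $f\in\mathcal F$ let $\sF_f$ be the group of $u\in\mathbb T^\bbN$, viewed as diagonal operators, such that $u(i)-u(j)$ tends to $0$ on $\Delta_f$. These groups decrease as $f$ increases, and each contains a nonconvergent sequence. Since the basis of $X$ is shrinking, every $T\in\cB(X)$ satisfies $T\equiv\sum_{|k-l|\leq1}P_{J_k}TP_{J_l}$ for some partition into finite intervals $J_k$. Hence $T$ commutes modulo compact operators with $\sF_f$ for all large $f$.

Using $\CH$, choose an increasing cofinal sequence $(f_\alpha)_{\alpha<\omega_1}$ in $\mathcal F$ and elements $w_\alpha\in\sF_\alpha\setminus\sF_{\alpha+1}$, where $\sF_\alpha=\sF_{f_\alpha}$. We define $u_s\in\mathbb T^\bbN$, for $s\in2^{<\omega_1}$, so that $u_tu_s^{-1}\in\sF_\alpha$ whenever $t$ extends $s\in2^\alpha$. Let $u_\emptyset=1$, and for $s\in2^\alpha$ let $u_{s0}=u_s$ and $u_{s1}=w_\alpha u_s$.

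Suppose that $s$ has limit length $\sup_n\alpha_n$, with $(\alpha_n)$ increasing, and write $u^n=u_{s\restriction\alpha_n}$. Choose an increasing sequence $(m_n)$ such that, for all $l\leq n$, we have $m_{n+1}>f_{\alpha_l}(m_n)$ and $u^n/u^l$ has oscillation at most $2^{-n}$ on $[i,f_{\alpha_l}(i)]$ for $i\geq m_n$. Let $u_s=\lambda_nu^n$ on $[m_n,m_{n+1}]$, with the scalars $\lambda_n\in\mathbb T$ chosen so that the definitions agree at the endpoints. Then $u_s/u^l\in\sF_{\alpha_l}$ for all $l$, as required.

For $z\in2^{\omega_1}$, the class of $u_{z\restriction\alpha}Tu_{z\restriction\alpha}^{-1}$ is eventually constant in $\alpha$, and this defines an automorphism $\Phi_z$. Suppose that $z$ and $z'$ first differ at $\alpha$. Choose pairwise disjoint pairs $(i_k,j_k)\in\Delta_{f_{\alpha+1}}$ with $\inf_k|w_\alpha(i_k)-w_\alpha(j_k)|>0$. Modulo compact operators, $T=\sum e_{j_ki_k}$ commutes with $\sF_{\alpha+1}$ but not with $w_\alpha$. So $\Phi_z(T)\neq\Phi_{z'}(T)$. There are only $2^{\aleph_0}$ inner automorphisms.
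\end{proof}

By Corollary~\ref{cor:iso} and Proposition~\ref{prop:CH}, the existence of an outer automorphism of $\cQ(X)$ is independent of $\ZFC$ for $X=c_0$ and for $X=\ell_p$ with $1<p<\infty$. We do not know whether the full principle $\EP(\ell_1)$ is a theorem of $\ZFC$. Nor do our arguments reach $L_p[0,1]$ for $p\neq2$, since they rely on every bounded sequence of blocks having a bounded sum.

\end{document}
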